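\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CH}{\mathbb C H}
\newcommand{\RH}{\mathbb R H}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\PO}{\mathrm{PO}}
\newcommand{\Lk}{\mathrm{Lk}}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\OO}{\mathcal O}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{Complex hyperbolic geometry and Gromov--Thurston manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
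\keywords{Complex hyperbolic Kleinian groups, Gromov--Thurston manifolds, strict hyperbolization, spherical CR structures, thin groups}

\begin{abstract}
We show that the tangent bundle of a Gromov--Thurston $n$-manifold with cone angle larger than $2\pi$ carries a complete, convex cocompact complex hyperbolic metric, provided that the underlying hyperbolic manifold has large injectivity radius. Thus, for every $n\geq 4$, there are convex cocompact subgroups of $\PU(n,1)$ whose limit set is an $(n-1)$-sphere and which are not isomorphic to lattices. Some of them are Zariski dense subgroups of cocompact arithmetic lattices. We also prove that, up to a positive multiple, every system of Pontryagin numbers is realized by a closed aspherical $n$-manifold whose fundamental group is convex cocompact in $\PU(n,1)$. In all these examples, the critical exponent can be made arbitrarily close to $n-1$.
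\end{abstract}

\maketitle

\section{Introduction}

A closed real hyperbolic manifold $M=\Gamma\backslash\RH^n$ has a natural complexification, the complex hyperbolic manifold $\Gamma\backslash\CH^n$. This manifold is convex cocompact and diffeomorphic to the tangent bundle of $M$, and the limit set of $\Gamma$ is a sphere of dimension $n-1$. For $n=2$, many other disc bundles over closed surfaces are complex hyperbolic \cite{GKL,AGG}. In any dimension, one can deform $\Gamma$ inside $\PU(n,1)$ by bending along totally geodesic hypersurfaces \cite{JM,Apa}. All these constructions give groups that are abstractly isomorphic to lattices.

This leads to the following problem. \emph{Let $\Gamma\subset\PU(n,1)$ be a convex cocompact group whose limit set is an $(n-1)$-sphere. Is $\Gamma$ isomorphic to a lattice in a Lie group? If not, which closed $n$-manifolds are homotopy equivalent to convex cocompact quotients of $\CH^n$?} Barbot and M\'erigot asked the corresponding question in anti-de Sitter geometry \cite[Question 8.7]{BM}. It was answered in the negative by Lee and Marquis in low dimensions \cite{LM}, and by Monclair, Schlenker and Tholozan in general \cite{MST}. In complex hyperbolic geometry, we know of no earlier example that is not isomorphic to a lattice.

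Our first examples are the manifolds of Gromov and Thurston \cite{GT}. Let $m\geq2$. By a \emph{wedge of angle $\pi/m$} we mean a compact connected hyperbolic $n$-manifold $C$ whose boundary is the union of two totally geodesic hypersurfaces $\partial_0C$ and $\partial_1C$, possibly disconnected, that meet at angle $\pi/m$ along their common boundary $\Sigma\neq\emptyset$. Glue $2k$ copies of $C$ in a cycle, using in turn the identity maps of $\partial_0C$ and of $\partial_1C$. The result is a closed smooth manifold $M_k$ with a hyperbolic cone metric of angle $2\pi k/m$ along $\Sigma$. In particular, $M_m$ is hyperbolic. Gromov and Thurston constructed wedges for which $M_m$ has arbitrarily large injectivity radius. They proved that $M_k$ has no hyperbolic metric if $n\geq4$ and $k\neq m$; in fact, $\pi_1(M_k)$ is then not commensurable to a lattice in any Lie group, see \cite[Section 1.1]{MST}.

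\begin{theorem}\label{th:GT}
Let $n\geq3$, $k>m\geq2$ and $\varepsilon>0$. There is a constant $R_0$ with the following property. Let $C$ be an $n$-dimensional wedge of angle $\pi/m$ such that $M_m$ has injectivity radius at least $R_0$. Then $\pi_1(M_k)$ is isomorphic to a convex cocompact subgroup $\Gamma\subset\PU(n,1)$ such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item the limit set of $\Gamma$ is homeomorphic to $S^{n-1}$, and the critical exponent of $\Gamma$ is less than $n-1+\varepsilon$;
\item $\Gamma$ is Zariski dense in $\PU(n,1)$;
\item $\Gamma\backslash\CH^n$ is diffeomorphic to the tangent bundle of $M_k$, and its boundary at infinity is diffeomorphic to the unit tangent bundle of $M_k$.
\end{enumerate}
\end{theorem}

In particular, the first question above has a negative answer for every $n\geq4$, and the unit tangent bundle of $M_k$ carries a uniformizable spherical CR structure. One could still expect such manifolds to share the basic invariants of hyperbolic manifolds, whose Pontryagin numbers vanish, at least when the critical exponent is close to $n-1$. Our second result shows that, rationally, there is no restriction on these numbers.

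\begin{theorem}\label{th:pontryagin}
Let $N$ be a closed connected oriented smooth manifold of dimension $n\geq2$, and let $\varepsilon>0$. There are an integer $d\geq1$ and a closed connected oriented aspherical PL $n$-manifold $M$ such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item the Pontryagin numbers of $M$ are $d$ times those of $N$;
\item $\pi_1(M)$ is isomorphic to a convex cocompact subgroup of $\PU(n,1)$ whose limit set is homeomorphic to $S^{n-1}$ and whose critical exponent is less than $n-1+\varepsilon$.
\end{enumerate}
\end{theorem}

For right-angled wedges, the construction can be carried out over a ring of integers. Let $k\geq3$ and $\zeta_k=e^{2\pi i/k}$. Let $\mathbb F\subset\RR$ be a totally real number field, different from $\QQ$, that contains $\cos(2\pi/k)$. Choose a positive element $a\in\OO_{\mathbb F}$ that is negative under all other embeddings of $\mathbb F$, and put
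\begin{equation}\label{eq:form}
h=-a|x_0|^2+|x_1|^2+\dots+|x_n|^2 .
\end{equation}
Then $\PU(h,\OO_{\mathbb F(\zeta_k)})$ is a cocompact arithmetic lattice in $\PU(n,1)$.

\begin{theorem}\label{th:thin}
For $n\geq3$, the lattice $\PU(h,\OO_{\mathbb F(\zeta_k)})$ contains a Zariski dense convex cocompact subgroup isomorphic to the fundamental group of a Gromov--Thurston $n$-manifold of cone angle $k\pi$.
\end{theorem}

\begin{remarks}
\begin{enumerate}[label=(\arabic*),wide]
\item Let $n\geq3$. By a theorem of Bonk and Kleiner \cite{BK}, a convex cocompact group with limit set $S^{n-1}$ and critical exponent equal to $n-1$ acts cocompactly on a totally geodesic copy of $\RH^n$. For $n\geq 4$, our results show that there is no gap in this rigidity theorem for subgroups of $\PU(n,1)$.

\item Gromov and Thurston observed that their groups are convex cocompact in $\PO(n+1,1)$, hence in $\PU(n+1,1)$, if the cone angle is slightly less than $2\pi$ and the injectivity radius is large. Kapovich constructed convex projective structures for cone angles less than $2\pi$ \cite{Kap}, and \cite{MST} gives representations in $\mathrm O(n,2)$ for cone angles larger than $2\pi$. Like these authors, we bend along the faces of the wedges and solve a closing problem for a polygon around $\Sigma$. Our polygon is Legendrian, which is why no extra dimension is needed.

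\item The manifolds in Theorem \ref{th:pontryagin} are obtained by the strict hyperbolization of Charney and Davis \cite{CD}. We use pieces with wide collars, as Ontaneda does in \cite{Ont}, and apply them to a variant of a construction of Gaifullin \cite{Gai08}. Strictly hyperbolized groups are virtually special \cite{LR} and therefore admit Anosov representations \cite{DFWZ}, but these results do not bound the dimension of the representation in terms of $n$.

\item Pieces of real forms of $\CH^n$ that meet along mirrors of complex reflections were glued by Allcock, Carlson and Toledo \cite{ACT} and by de Gaay Fortman \cite{dGF1,dGF2}. In those papers the glued space is a real hyperbolic orbifold. We use their orthogonality argument for short roots in Section \ref{sec:thin}.

\item We do not know whether the hypothesis on the injectivity radius in Theorem \ref{th:GT} is necessary, or whether one can take $d=1$ in Theorem \ref{th:pontryagin}.
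\end{enumerate}
\end{remarks}

\subsection{Overview of this paper}
Section \ref{sec:prelim} contains an estimate for cones in $\CH^n$ and a lemma on Coxeter chambers. In Section \ref{sec:gluing}, we prove a general gluing theorem that produces convex cocompact subgroups of $\PU(n,1)$. We apply it to wedges in Section \ref{sec:GT} and to hyperbolized cubes in Section \ref{sec:cubes}, which gives Theorems \ref{th:GT} and \ref{th:pontryagin}. Theorem \ref{th:thin} is proved in Section \ref{sec:thin}.

\section{Notation}

Let $\CH^n$ be the space of negative lines in $\CC^{n,1}$. We identify it with $\CC^n$ by
\[
x\longmapsto[x_0:x],\qquad x_0=\sqrt{1+|x|^2},
\]
and normalize the metric by $\cosh d(x,y)=|x_0y_0-\langle x,y\rangle|$. In these coordinates $\mathrm U(n)$ acts linearly, and $\RH^n=\RR^n$ is totally geodesic of curvature $-1$. The same is then true of every Lagrangian subspace $g\RR^n$, $g\in\mathrm U(n)$. We view $\RR^n$ also as the subspace $x_0=0$ of $\RR^{n,1}$. A unit vector $\alpha\in\RR^n$ is then the inward unit normal of the hyperbolic half-space $\{x\in\RR^n\mid\langle x,\alpha\rangle\geq0\}$.

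We write $(x|y)_w$ for the Gromov product, and fix $\delta_0$ such that
\[
(x|z)_w\geq\min\{(x|y)_w,(y|z)_w\}-\delta_0\qquad\text{for all }x,y,z,w\in\CH^n .
\]
A finitely generated subgroup $\Gamma\subset\PU(n,1)$ is convex cocompact if and only if its orbit maps are quasi-isometric embeddings. Its limit set $\Lambda\subset S^{2n-1}$ is then homeomorphic to the Gromov boundary of $\Gamma$. Moreover, the critical exponent $\delta(\Gamma)$ is the Hausdorff dimension of $\Lambda$ for the visual metric, which is comparable to $|1-\langle x,y\rangle|^{1/2}$; see \cite{Bou}. Thus $\Lambda$ has dimension at most $\delta(\Gamma)$ for the round metric.

\section{Preliminaries on Lagrangian cones and Coxeter chambers}\label{sec:prelim}

\subsection{The distortion of a cone}

\begin{lemma}\label{lem:cone}
Let $\cK\subset\CC^n=\CH^n$ be a finite union of convex polyhedral cones with apex $0$, each contained in a Lagrangian subspace. Let $d_\cK$ be the induced path metric. There is $\lambda\geq1$ such that, for all $x,y\in\cK$,
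\[
d_\cK(x,y)\leq\lambda\, d(x,y)\qquad\text{and}\qquad d_\cK(x,y)\leq d(x,y)+2\log\lambda .
\]
\end{lemma}

\begin{proof}
We may assume that $x,y\neq0$. Write $|x|=\sinh r$ and $|y|=\sinh s$, and let $\theta$ be the euclidean angle between $x$ and $y$. Since $\cosh d(x,y)\geq x_0y_0-\mathrm{Re}\langle x,y\rangle$, we have
\begin{equation}\label{eq:lower}
\sinh^2\frac{d(x,y)}2\geq\sinh^2\frac{r-s}2+\sinh r\,\sinh s\,\sin^2\frac\theta2 .
\end{equation}
The link $L=\cK\cap S^{2n-1}$ is a finite spherical polyhedron. Let $\theta_L$ be the minimum of $\pi$ and the path distance in $L$ between the directions of $x$ and $y$. For convex polyhedral cones $A$ and $B$, the euclidean distance from a point of $A$ to $A\cap B$ is bounded by a constant times its distance to $B$. Hence $\theta_L\leq\lambda\theta$ for some $\lambda\geq1$ that depends only on $\cK$. By concavity of the sine, $\sin(\theta_L/2)\leq\lambda\sin(\theta/2)$.

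If $\theta_L<\pi$, the cone over a shortest path in $L$ unfolds to a sector of angle $\theta_L$ in the hyperbolic plane. If $\theta_L=\pi$, we can join $x$ to $y$ through $0$. In both cases,
\begin{equation}\label{eq:upper}
\sinh^2\frac{d_\cK(x,y)}2\leq\sinh^2\frac{r-s}2+\sinh r\,\sinh s\,\sin^2\frac{\theta_L}2 .
\end{equation}
By \eqref{eq:lower} and \eqref{eq:upper}, we have $\sinh(d_\cK/2)\leq\lambda\sinh(d/2)$. For $t\geq0$, the number $\lambda\sinh t$ is at most $\sinh(\lambda t)$ and at most $\sinh(t+\log\lambda)$. This gives both inequalities.
\end{proof}

\subsection{Sparse chambers}

\begin{definition}
A \emph{chamber} is a compact quotient $C=\Gamma_C\backslash\wt C$. Here $\wt C\subset\RH^n$ is a locally finite convex polyhedron of dimension $n$ whose dihedral angles are submultiples of $\pi$, and $\Gamma_C$ is a discrete group of isometries acting freely on $\wt C$. We call $C$ \emph{$R$-sparse} if facets of $\wt C$ have a common point whenever their supporting hyperplanes all meet one closed ball of radius $R$.
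\end{definition}

The polyhedron $\wt C$ is a fundamental domain for the discrete group generated by the reflections in its facets. Consequently, the inward unit normals $\nu_F\in\RR^{n,1}$ of distinct facets have non-positive products, and a face of codimension $j$ lies in exactly $j$ facets. We count $\wt C$ among its own faces. A wedge is a chamber.

\begin{lemma}\label{lem:sparse}
Let $X=\Pi\backslash\RH^n$ be a closed hyperbolic manifold. Let $\Pi'$ be a group of isometries that contains $\Pi$ as a normal subgroup of index $\ell$, and that contains the reflections in the facets of $\wt C$. If the injectivity radius of $X$ exceeds $2\ell R$, then $C$ is $R$-sparse.
\end{lemma}

\begin{proof}
Let $F_1,\dots,F_j$ be facets whose hyperplanes meet the ball $B(p,R)$, and let $W$ be the group generated by the reflections in them. Each generator moves $p$ by at most $2R$. The subgroup $W\cap\Pi$ has index at most $\ell$ in $W$, so by Schreier's lemma it is generated by words of length less than $2\ell$. These words move $p$ by at most $4\ell R$, hence are trivial. Thus $W$ is finite.

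It follows that the Gram matrix of the $\nu_{F_i}$ is positive definite. Its off-diagonal entries are non-positive, so its inverse has non-negative entries. Take $x\in\wt C$, viewed as a point of the hyperboloid in $\RR^{n,1}$. The projection of $x$ to $\bigcap\nu_{F_i}^\perp$ is a timelike vector $y=x-\sum c_i\nu_{F_i}$ with all $c_i\geq0$. For any other facet $F$ we have $\langle y,\nu_F\rangle\geq\langle x,\nu_F\rangle\geq0$. So $y$ defines a point of $F_1\cap\dots\cap F_j$.
\end{proof}

\section{Gluing real chambers inside the complex ball}\label{sec:gluing}

\subsection{Gluing data}
Let $C$ be a chamber and $\cS$ a finite set. Suppose that we are given the following, invariantly under $\Gamma_C$:
\begin{itemize}
\item for each face $E$ of $\wt C$, an equivalence relation $\sim_E$ on $\cS$, such that $\sim_{\wt C}$ is equality and $c\sim_{E'}c'$ implies $c\sim_Ec'$ whenever $E\subset E'$;
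\item for each facet $F$, a unit vector $\alpha_F\in\RR^n$, such that $\langle\alpha_F,\alpha_{F'}\rangle=\langle\nu_F,\nu_{F'}\rangle$ whenever $F$ meets $F'$;
\item for each $c\in\cS$, an element $g_c\in\mathrm U(n)$.
\end{itemize}
For a face $E$, let $N_E\subset\CC^n$ be the complex span of the $\alpha_F$ with $F\supset E$, and put
\[
\Delta_E=\{x\in\RR^n\mid\langle x,\alpha_F\rangle\geq0\text{ for all }F\supset E\}.
\]
For $x\in\Delta_E$, let $E(x)$ be the intersection of the facets $F\supset E$ with $\langle x,\alpha_F\rangle=0$. The empty intersection is understood to be $\wt C$.

\begin{definition}\label{def:datum}
These objects form a \emph{gluing datum} if the following conditions hold whenever $c\sim_Ec'$.
\begin{enumerate}[label=(G\arabic*)]
\item The element $g_c^{-1}g_{c'}$ is the identity on $N_E^\perp$.
\item If $x,x'\in\Delta_E$ and $g_cx=g_{c'}x'$, then $x=x'$ and $c\sim_{E(x)}c'$.
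\end{enumerate}
Let $Y'$ be the quotient of $\cS\times\wt C$ in which $(c,x)$ is identified with $(c',x)$ if $x$ lies in the relative interior of a face $E$ and $c\sim_Ec'$. The \emph{glued space} is $\Gamma_C\backslash Y'$, with its piecewise hyperbolic path metric.
\end{definition}

The rest of this section is devoted to the proof of the following result.

\begin{theorem}\label{th:gluing}
Fix a finite set $A\subset\RR^n$ of unit vectors, a finite family $(g_c)_{c\in\cS}$ in $\mathrm U(n)$, and $\varepsilon>0$. There is $R>0$ with the following property. Consider a gluing datum on an $R$-sparse chamber, with the given $g_c$ and with all $\alpha_F$ in $A$. Let $Y$ be a component of the glued space. Then there are a representation $\rho\colon\pi_1(Y)\to\PU(n,1)$ and a $\rho$-equivariant bi-Lipschitz embedding
\[
f\colon\wt Y\longrightarrow\CH^n
\]
of the universal cover of $Y$. The representation $\rho$ is faithful, and its image is convex cocompact with critical exponent less than $n-1+\varepsilon$.
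\end{theorem}

\subsection{The developing map}\label{sec:developing}
Let $E$ be a face, and let $\wt C_E$ be the complement in $\wt C$ of the facets that do not contain $E$. Choose $h_E\in\mathrm O^+(n,1)$ that sends a point of the relative interior of $E$ to $0$, and that sends $\nu_F$ to $\alpha_F$ for each $F\supset E$. Then $h_E(\wt C_E)$ is a convex open subset of $\Delta_E$ that contains $0$.

For $c\in\cS$, let $U_{E,c}\subset Y'$ be the open set of points $(c',x)$ with $c'\sim_Ec$ and $x\in\wt C_E$. Define
\begin{equation}\label{eq:chart}
\psi_{E,c}\colon U_{E,c}\longrightarrow\cK_{E,c}=\bigcup_{c'\sim_Ec}g_{c'}\Delta_E,\qquad(c',x)\longmapsto g_{c'}h_E(x).
\end{equation}
This map is well defined by (G1) and injective by (G2). It is a length-preserving homeomorphism onto a star-shaped open subset of the cone $\cK_{E,c}$. In particular, $U_{E,c}$ is contractible.

\begin{lemma}\label{lem:developing}
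There are a representation $\rho\colon\pi_1(Y)\to\PU(n,1)$ and a $\rho$-equivariant map $f\colon\wt Y\to\CH^n$ that agrees with $\psi_{E,c}$, up to an element of $\PU(n,1)$, on each lift of each $U_{E,c}$.
\end{lemma}

\begin{proof}
Let $(c,x)\in U_{E,c}$, with $x$ in the relative interior of a face $E'\supset E$. The element $u=h_Eh_{E'}^{-1}$ is the identity on $N_{E'}$ and preserves the orthogonal complement of $N_{E'}$ in $\CC^{n,1}$. By (G1), it commutes with $g_c^{-1}g_{c'}$ for every $c'\sim_{E'}c$. Therefore,
\[
g_{c'}h_E=(g_c\,u\,g_c^{-1})\,g_{c'}h_{E'}\qquad\text{for all }c'\sim_{E'}c .
\]
So $\psi_{E,c}$ and $\psi_{E',c}$ differ near $(c,x)$ by an element of $\PU(n,1)$. The same computation compares two choices of $h_E$. Hence any two charts differ locally by an element of $\PU(n,1)$, and $\Gamma_C$ preserves the atlas. These elements are unique, because an element of $\PU(n,1)$ that fixes an open subset of $\RH^n$ pointwise is the identity. Continuation along paths now defines $f$ and $\rho$.
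\end{proof}

\subsection{From local to global}
Only finitely many cones $\cK_{E,c}$ can be formed from $A$ and the $g_c$. Let $\lambda$ be a constant for which Lemma \ref{lem:cone} holds for all of them, and put $\kappa=2\log\lambda$. These constants do not depend on the chamber. We write $d_Y$ for the metric on $\wt Y$.

\begin{lemma}\label{lem:local}
Suppose that $C$ is $R$-sparse, with $R\geq2$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $d_Y(x,y)\leq R$, then
\[
\max\{\lambda^{-1}d_Y(x,y),\ d_Y(x,y)-\kappa\}\leq d(f(x),f(y))\leq d_Y(x,y).
\]
\item Every ball of radius $R$ in $\wt Y$ is covered by at most $Q=b_n|\cS|e^{(n-1)R}$ balls of radius one, where $b_n$ depends only on $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(c,p)\in Y'$ be the image of $x$. Let $E$ be the intersection of all facets whose hyperplanes meet $B(p,R)$; it is a face since $C$ is $R$-sparse. The set $B(p,R)\cap\wt C$ is contained in $\wt C_E$, and $h_E$ maps it onto $B(h_E(p),R)\cap\Delta_E$.

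The projections $\wt Y\to\wt C$ and $\cK_{E,c}\to\Delta_E$ preserve lengths. So a path in $\wt Y$ of length at most $R$ that starts at $x$ stays in a lift of $U_{E,c}$. Likewise, a path in $\cK_{E,c}$ of length at most $R$ that starts at $\psi_{E,c}(x)$ stays in $\psi_{E,c}(U_{E,c})$. Thus $d_Y(x,y)$ equals the distance in $\cK_{E,c}$ between the images of $x$ and $y$, and (i) follows from Lemmas \ref{lem:cone} and \ref{lem:developing}.

We also see that the ball of radius $R$ about $x$ lies in the union of at most $|\cS|$ copies of the convex set $B(p,R)\cap\wt C\subset\RH^n$. This gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:gluing}]
Let $R>\max\{2,\,8(\kappa+\delta_0)\}$, and let $x,y\in\wt Y$ with $d_Y(x,y)>R$. Divide a shortest path from $x$ to $y$ into $J$ segments of equal length $L\in[R/4,R/2]$, and let $z_0,\dots,z_J\in\CH^n$ be the images of the division points. By Lemma \ref{lem:local},
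\[
L-\kappa\leq d(z_{j-1},z_j)\leq L,\qquad(z_{j-1}|z_{j+1})_{z_j}\leq\kappa/2 .
\]
We claim that $(z_0|z_{j+1})_{z_j}\leq\kappa/2+\delta_0$ for $1\leq j<J$. This holds for $j=1$. If it holds for $j-1$, then
\[
(z_0|z_{j-1})_{z_j}=d(z_{j-1},z_j)-(z_0|z_j)_{z_{j-1}}\geq L-\tfrac32\kappa-\delta_0>\kappa/2+\delta_0 .
\]
On the other hand,
\[
\min\{(z_{j-1}|z_0)_{z_j},(z_0|z_{j+1})_{z_j}\}\leq(z_{j-1}|z_{j+1})_{z_j}+\delta_0\leq\kappa/2+\delta_0 .
\]
This proves the claim. It implies that $d(z_0,z_{j+1})\geq d(z_0,z_j)+L-2\kappa-2\delta_0$, and therefore
\begin{equation}\label{eq:global}
d(f(x),f(y))\geq\Big(1-\frac{8(\kappa+\delta_0)}R\Big)\,d_Y(x,y).
\end{equation}
Together with Lemma \ref{lem:local}(i), this shows that $f$ is a bi-Lipschitz embedding. Since $\pi_1(Y)$ acts freely, properly and cocompactly on $\wt Y$, the representation $\rho$ is faithful and its image $\Gamma$ is convex cocompact.

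By Lemma \ref{lem:local}(ii) and induction, a ball of radius $j(R-1)+1$ in $\wt Y$ is covered by at most $Q^j$ unit balls. Each unit ball contains a bounded number of points of a given orbit. In view of \eqref{eq:global}, we obtain
\[
\delta(\Gamma)\leq\Big(1-\frac{8(\kappa+\delta_0)}R\Big)^{-1}\cdot\frac{(n-1)R+\log(b_n|\cS|)}{R-1}.
\]
The right hand side tends to $n-1$ as $R\to\infty$.
\end{proof}

\section{Gromov--Thurston manifolds as totally real spines}\label{sec:GT}

In this section, $n\geq3$ and $k>m\geq2$, and $C$ is a wedge of angle $\pi/m$.

\subsection{A Legendrian polygon}\label{sec:polygon}
Define $t\in(0,\pi/4]$ by
\[
\cos(2t)=\frac{\cos(\pi/m)}{\cos(\pi/k)} .
\]
For $j\in\ZZ/2k$, let $v_j=(\cos(j\pi/k),\sin(j\pi/k))\in\RR^2$. Let $v_j^\perp$ be the image of $v_j$ under the rotation by $\pi/2$, and put
\begin{equation}\label{eq:uj}
u_j=\cos(t)\,v_j+i(-1)^j\sin(t)\,v_j^\perp\in\CC^2 .
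\end{equation}
Let $P_j$ be the real convex cone spanned by $u_j$ and $u_{j+1}$, and let $P=\bigcup_jP_j$.

\begin{lemma}\label{lem:polygon}
Each $P_j$ is a sector of angle $\pi/m$ in a Lagrangian plane. The cone $P$ is the graph $\{x+i\beta(x)\}$ of a continuous map $\beta\colon\RR^2\to\RR^2$ that is linear and symmetric on the sector between $v_j$ and $v_{j+1}$, for each $j$. The map $\beta$ is not linear.
\end{lemma}

\begin{proof}
The $u_j$ are unit vectors. The real part of $\langle u_j,u_{j+1}\rangle$ is $\cos(2t)\cos(\pi/k)=\cos(\pi/m)$. Its imaginary part is a multiple of $v_j^\perp\cdot v_{j+1}+v_j\cdot v_{j+1}^\perp=0$. This proves the first assertion.

Taking real parts maps $P_j$ bijectively onto the sector between $v_j$ and $v_{j+1}$, and these $2k$ sectors tile $\RR^2$. The graph of a linear map is Lagrangian if and only if the map is symmetric, so the second assertion follows.

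Finally, $v_0+v_2=2\cos(\pi/k)v_1$, whereas $\beta(v_0)+\beta(v_2)=-2\cos(\pi/k)\beta(v_1)\neq0$.
\end{proof}

We now define a gluing datum on $C$. Let $a_0,a_1\in\RR^2\subset\RR^n$ be unit vectors at angle $\pi/m$. Let $\alpha_0\perp a_0$ and $\alpha_1\perp a_1$ be the inward unit normals of the plane sector that they span. We read the indices of $a_j$, $\alpha_j$ and $\partial_jC$ modulo two. Put $\cS=\ZZ/2k$.
\begin{itemize}
\item If $F$ is a facet over $\partial_eC$, put $\alpha_F=\alpha_e$, and let the classes of $\sim_F$ be the pairs $\{j-1,j\}$ with $j\equiv e\bmod2$.
\item If $E$ has codimension two, let $\sim_E$ have a single class.
\item Let $g_j\in\mathrm U(2)\subset\mathrm U(n)$ send $a_j$ to $u_j$ and $a_{j+1}$ to $u_{j+1}$.
\end{itemize}
The $g_j$ exist by Lemma \ref{lem:polygon}. Condition (G1) holds because $g_{j-1}^{-1}g_j$ fixes $a_j$. Condition (G2) holds in codimension two because the real parts of the $P_j$ tile $\RR^2$. It holds for a facet because the real parts of the two half-spaces involved are opposite half-spaces. The glued space is $M_k$.

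From now on, we assume that $C$ is $R$-sparse, with $R$ given by Theorem \ref{th:gluing} for this datum and some $\varepsilon<1$. Put $\Gamma=\rho(\pi_1(M_k))$ and $Z=\Gamma\backslash\CH^n$. The map $f$ descends to an embedding $\bar f\colon M_k\to Z$. Since the cone angle exceeds $2\pi$, the PL manifold $M_k$ is locally $\mathrm{CAT}(-1)$. Hence it is aspherical, $\bar f$ is a homotopy equivalence, and the boundary of $\wt M_k$ is homeomorphic to $S^{n-1}$ by \cite[Section 3b]{DJ}.

\begin{lemma}\label{lem:dense}
The group $\Gamma$ is Zariski dense in $\PU(n,1)$.
\end{lemma}

\begin{proof}
The limit set of $\Gamma_C$ is the ideal boundary of $\wt C$. Consider two facets of $\wt C$ that meet. Each is bounded by disjoint copies of $\RH^{n-2}$ and has a cocompact stabilizer, so it is not a half-space of its hyperplane. It therefore has at least two boundary components, and its ideal boundary spans its hyperplane. Thus the limit set of $\Gamma_C$ lies in no proper round subsphere of $\partial\RH^n$. By \cite{CG}, the Zariski closure of $\Gamma_C$ has Lie algebra $\mathfrak{so}(n,1)$.

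Up to conjugation, the Lie algebra of the Zariski closure of $\Gamma$ consequently contains the Lie algebras of the stabilizers of all the real forms $g_j\RH^n$. These real forms are not all equal, by Lemma \ref{lem:polygon}. As $\mathfrak{so}(n,1)$ is a maximal subalgebra of $\mathfrak{su}(n,1)$, the lemma follows.
\end{proof}

\subsection{Smoothing}

\begin{proposition}\label{prop:smoothing}
The map $\bar f$ is homotopic to a smooth totally real embedding $M_k\to Z$.
\end{proposition}

\begin{proof}
We use homogeneous coordinates. Near a lift of $\Sigma$, the image of $f$ consists of the points $[x+w]$, where $x$ lies on the hyperboloid in $\RR^{n-2,1}$ and $w\in P$ satisfies $|w|<r_0$, for some small $r_0>0$. The stabilizer of this lift acts trivially on $w$. If we replace $P$ by a totally real surface in $\CC^2$, then these points form a totally real submanifold. Indeed, $x+w$ and the tangent spaces of the hyperboloid and of the surface span $\CC^{n,1}$ over $\CC$.

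Near a facet and away from $\Sigma$, the image of $f$ consists of the points $[x+y\nu]$. Here $x$ lies on the hyperboloid of the facet, $\nu$ is its unit normal, and $y$ is a small point on a broken line $\RR_{\geq0}\cup\omega\RR_{\geq0}\subset\CC$, with $|\omega|=1$ and $\omega\neq1$. Orient this broken line. Round off its corner inside the disc of radius $\eta$, in such a way that all tangent vectors are non-negative combinations of its two directions. We do this along all facets, outside a neighbourhood of $\Sigma$ that is much thinner than $r_0$. For small $\eta$, the result is smooth, embedded and totally real there.

In the region $r_0/2<|w|<r_0$, this operation replaces $P$ by a smooth surface $P_\eta\subset\CC^2$. Near the ray through $u_j$, the surface $P_\eta$ consists of the points
\[
w=s\,u_j+\sqrt{1-s^2}\;y\,\nu,
\]
where $s$ is real, $\nu\perp u_j$, and $y$ lies on the rounded curve. As $\eta\to0$, the surfaces $P_\eta$ converge to $P$. Their tangent planes near this ray accumulate only on planes spanned by $u_j$ and $z\nu$, with $z$ a convex combination of the two directions of the broken line. Such a plane is Lagrangian. Its projection to $\RR^2$ is an orientation-preserving isomorphism, because the determinant of this projection is $\RR$-linear in $z$ and positive for the two extreme values.

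It follows that, over a fixed annulus in $\RR^2$, the surface $P_\eta$ is the graph of a smooth map $\beta_\eta$. Moreover, $\beta_\eta\to\beta$ uniformly, and the skew-symmetric part of $d\beta_\eta$ tends to zero uniformly. Let $\beta^\eta$ be a mollification of $\beta$ at scale $\eta$; its derivative is symmetric. Let $\chi$ be a fixed cut-off function that equals $0$ on the disc inside the annulus and near the inner boundary, and $1$ near the outer boundary. Put
\[
\beta'=\chi\beta_\eta+(1-\chi)\beta^\eta .
\]
For small $\eta$, the skew-symmetric part $S$ of $d\beta'$ has norm less than one at every point. Then
\[
\mathrm{Re}\,\langle(1+i\,d\beta')z,z\rangle=|z|^2+\langle iSz,z\rangle>0\qquad\text{for }0\neq z\in\CC^2 .
\]
So $1+i\,d\beta'$ is invertible, which means that the graph of $\beta'$ is a totally real disc.

We insert this disc in place of the cone $P$. We obtain a smooth totally real submanifold of $Z$, close to $\bar f(M_k)$. It arises from $M_k$ by removing $\Sigma\times D^2$ and gluing it back by the product of the identity of $\Sigma$ and a diffeomorphism of the circle. Hence it is diffeomorphic to $M_k$, and the resulting embedding is homotopic to $\bar f$.
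\end{proof}

\subsection{The diffeomorphism type of the quotient}

\begin{proof}[Proof of Theorem \ref{th:GT}]
We may assume that $\varepsilon<1$. The dihedral group of order $2m$ acts on $M_m$ with fundamental domain $C$. Apply Lemma \ref{lem:sparse} to the group of all lifts of this action to $\RH^n$. It shows that $C$ is $R$-sparse if $R_0>4mR$. Assertion (i) now follows from Theorem \ref{th:gluing} and Section \ref{sec:polygon}, and (ii) is Lemma \ref{lem:dense}.

Let $\Omega=S^{2n-1}-\Lambda$. The manifold $Z$ is the interior of the compact smooth manifold $\overline Z=\Gamma\backslash(\CH^n\cup\Omega)$. For the round metric, $\Lambda$ has Hausdorff dimension less than $n-1+\varepsilon<2n-3$. Thus almost every rotation of a smooth arc or disc in $S^{2n-1}$ misses $\Lambda$, so that $\Omega$ is connected and simply connected. Therefore, $\pi_1(\partial\overline Z)=\Gamma$.

Embed $M_k$ in $Z$ as in Proposition \ref{prop:smoothing}. Let $T$ be a closed tubular neighbourhood, and let $W$ be the closure of $\overline Z-T$. Since $M_k$ has codimension $n\geq3$, both boundary components of $W$ include into $W$ by isomorphisms on fundamental groups. The inclusion $T\subset\overline Z$ is a homotopy equivalence, so $H_\ast(W,\partial T;\ZZ\Gamma)=0$ by excision. By Poincar\'e--Lefschetz duality, $H_\ast(W,\partial\overline Z;\ZZ\Gamma)=0$ as well. Hence $W$ is an $h$-cobordism of dimension $2n\geq6$.

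The Whitehead group of a torsion-free hyperbolic group vanishes \cite{BLR}, so $W$ is a product by the $s$-cobordism theorem. Thus $\overline Z$ is diffeomorphic to the normal disc bundle of $M_k$. As $M_k$ is totally real, multiplication by $i$ identifies its normal bundle with its tangent bundle. This proves (iii).
\end{proof}

\section{Hyperbolized manifolds with prescribed Pontryagin numbers}\label{sec:cubes}

Let $\Theta_q$ be the graph with two vertices $0$ and $1$, joined by $q$ edges. We label these edges by the $q$-th roots of unity.

\begin{definition}
A \emph{labelled complex} is a finite cube complex $K$, in which every cube lies in an $n$-cube, together with a locally injective cubical map $K\to(\Theta_q)^n$ for some $q$. We write $p\colon K\to[0,1]^n$ for its composition with the natural folding map $(\Theta_q)^n\to[0,1]^n$.
\end{definition}

We first construct labelled manifolds with prescribed Pontryagin numbers, and then hyperbolize them.

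\subsection{Labelled manifolds}
We denote barycentric subdivision by a prime. We need the existence of local formulae for Pontryagin numbers, see \cite{LeR,Gai04}.

\begin{theorem}[Levitt--Rourke, Gaifullin]\label{th:local}
Let $\mathbf p$ be a rational Pontryagin number in dimension $n$. There is a rational-valued function $\phi$ on isomorphism classes of oriented combinatorial $(n-1)$-spheres, which changes sign with the orientation, such that
\[
\mathbf p(T)=\sum_v\phi(\Lk_T(v))
\]
for every closed oriented combinatorial $n$-manifold $T$. The sum runs over the vertices of $T$.
\end{theorem}

The construction in the next proof is modelled on Gaifullin's construction of cubical manifolds with prescribed links \cite{Gai08}. We carry along an extra permutation, which provides the labels.

\begin{proposition}\label{prop:labelled}
Let $N$ be a closed connected oriented smooth $n$-manifold. There is a labelled complex $K$ which is a closed connected oriented PL $n$-manifold, whose vertex links are flag complexes, and whose Pontryagin numbers are a positive integer multiple of those of $N$.
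\end{proposition}

\begin{proof}
\emph{Step 1: Reflections.} Triangulate $N$, say with $l$ vertices. Its standard cubical subdivision is a subcomplex of $[0,1]^l$; from now on, $N$ denotes this cube complex. Let $\cF$ be the set of its cubes of all dimensions. For $\sigma\in\cF$ of positive dimension, define an involution $r_\sigma$ of the set $\cF$ as follows. On the faces of $\sigma$, it acts by the reflection of $\sigma$ in the first coordinate that is not constant on $\sigma$. It fixes all other elements of $\cF$. Since these reflections preserve the set of directions of each face, we have
\begin{equation}\label{eq:conjugation}
r_\sigma r_\tau r_\sigma=r_{r_\sigma(\tau)}\qquad\text{for }\tau\subset\sigma .
\end{equation}

\emph{Step 2: The complex.} For $I\subset\{1,\dots,n\}$, let $\Phi_I$ be the set of triples $(e,g,\sigma_\bullet)$, where $e\in(\ZZ/2)^n$, where $g$ is a permutation of $\cF$, and where $\sigma_\bullet=(\sigma_i)_{i\in I\cup\{0\}}$ is a chain of cubes of $N$ with $\dim\sigma_i=i$. For $i\in I$, define an involution of $\Phi_I$ by
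\[
s_i(e,g,\sigma_\bullet)=(e+e_i,\ g\,r_{\sigma_i},\ r_{\sigma_i}(\sigma_\bullet)),
\]
where $e_i$ is the $i$-th basis vector. Note that $r_{\sigma_i}$ fixes $\sigma_j$ for $j\geq i$, so $r_{\sigma_i}(\sigma_\bullet)$ is again a chain. By \eqref{eq:conjugation}, for $i<j$ both $s_is_j$ and $s_js_i$ send $(e,g,\sigma_\bullet)$ to
\[
(e+e_i+e_j,\ g\,r_{\sigma_i}r_{\sigma_j},\ r_{\sigma_j}r_{\sigma_i}(\sigma_\bullet)).
\]
Thus the $s_i$ define a free action of $(\ZZ/2)^I$ on $\Phi_I$.

Let $\widehat K$ be the cube complex with one cube $[0,1]^I$ for each orbit in $\Phi_I$, for each $I$. The facet on which the $i$-th coordinate equals $b\in\{0,1\}$ is obtained by choosing a representative whose vector $e$ has $i$-th coordinate $b$, and deleting $\sigma_i$. This is consistent because deleting $\sigma_i$ commutes with $s_j$ for $j\neq i$.

The vertices of $\widehat K$ are the triples $(e,g,v)$ with $v$ a vertex of $N$. The cubes at such a vertex correspond to the chains that start at $v$. Hence the link of $(e,g,v)$ is $\Lk_N(v)'$, which is a flag combinatorial sphere. So $\widehat K$ is a closed PL manifold.

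\emph{Step 3: The labels.} Put $q=|\cF|$, and identify $\cF$ with the set of edges of $\Theta_q$. The elements $g(\sigma_i)$ are not changed by any $s_j$. So there is a cubical map $\widehat K\to(\Theta_q)^n$ that sends the vertex $(e,g,v)$ to $e$, and that sends the $i$-th direction of the cube $(e,g,\sigma_\bullet)$ to the edge $g(\sigma_i)$. At a given vertex, the elements $g(\sigma_i)$ determine the chain $\sigma_\bullet$. Thus this map is locally injective.

\emph{Step 4: The orientation.} A maximal chain $\sigma_\bullet$ is an ordered $n$-simplex of $N'$, so the orientation of $N$ gives it a sign. At the corner $(e,g,\sigma_\bullet)$ of an $n$-cube of $\widehat K$, orient the cube by its ordered outgoing edges, multiplied by this sign. The involution $s_i$ reverses the $i$-th edge. It also reverses the sign of the chain, since it reflects $\sigma_i$ and fixes the larger cubes. So all corners of a cube give the same orientation. Maximal chains that differ in one term have opposite signs, so these orientations define an orientation of $\widehat K$. For it, the link of $(e,g,v)$ is $\Lk_N(v)'$ as an \emph{oriented} sphere.

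\emph{Step 5: The Pontryagin numbers.} Let $K$ be a component of $\widehat K$. If $v$ and $v'$ are the ends of an edge of $N$, then $s_1$ gives a bijection between the vertices of $K$ over $v$ and those over $v'$. So the number $d_1\geq1$ of vertices of $K$ over $v$ does not depend on $v$.

Apply Theorem \ref{th:local} to $K'$ and to $N''$. The function $\phi$ vanishes on every sphere that has an orientation-reversing automorphism. The link of the barycentre of a cube or simplex $\tau$ of positive dimension is a join with a factor $(\partial\tau)'$. It therefore has such an automorphism, and so does its barycentric subdivision. Consequently, only the vertices of $K$ and of $N$ contribute, and
\[
\mathbf p(K)=d_1\sum_v\phi(\Lk_N(v)'')=d_1\,\mathbf p(N).\qedhere
\]
\end{proof}

\subsection{Hyperbolization}\label{sec:hyperbolization}
We use the following consequence of \cite[Theorem 6.1]{CD}.

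\begin{theorem}[Charney--Davis]\label{th:CD}
There is a closed connected oriented hyperbolic $n$-manifold with $n$ closed, embedded, two-sided, totally geodesic hypersurfaces that meet orthogonally and have exactly one common point. Each of these hypersurfaces is a component of the fixed set of an isometric involution.
\end{theorem}

The lifts of the $n$ involutions that fix a given lift $o$ of the common point generate a group $(\ZZ/2)^n$. By residual finiteness, there are finite covers $X=\Pi\backslash\RH^n$ of arbitrarily large injectivity radius such that this group normalizes $\Pi$. Let $X_1,\dots,X_n\subset X$ be the images of the $n$ mirrors through $o$. They have at least one common point. All their common points have the same intersection sign, because they lie over the same point. So their intersection number is not zero, and we may assume that it is a positive integer $D$.

The Pontryagin--Thom construction gives a smooth map $\varphi\colon X\to(\RR/\ZZ)^n$ of degree $D$. It is transverse to the coordinate subtori, and $X_i$ is the zero set of its $i$-th coordinate. The fibre product of $\varphi$ and $[0,1]^n\to(\RR/\ZZ)^n$ is the manifold obtained by cutting $X$ along the $X_i$. Each of its components $C$ is a right-angled chamber. Given $R$, Lemma \ref{lem:sparse} with $\ell=2^n$ allows us to choose $X$ so that all these chambers are $R$-sparse.

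For a labelled complex $K$, define
\[
K_X=\{(y,x)\in K\times X\mid p(y)\equiv\varphi(x)\bmod\ZZ^n\}.
\]

\begin{proposition}\label{prop:cubical}
Let $K$ be a labelled complex and $\varepsilon>0$. If the injectivity radius of $X$ is large enough, then the fundamental group of each component of $K_X$ is isomorphic to a convex cocompact subgroup of $\PU(n,1)$ with critical exponent less than $n-1+\varepsilon$.
\end{proposition}

\begin{proof}
Let $C$ be one of the chambers above, and let $\cS$ be the set of $n$-cubes of $K$. Each face $E$ of $\wt C$ lies over a face $\square_E$ of $[0,1]^n$ of the same dimension.
\begin{itemize}
\item Put $c\sim_Ec'$ if $c$ and $c'$ have the same face over $\square_E$.
\item For a facet $F$, let $\alpha_F$ be the $i$-th basis vector, where $i$ is the coordinate that is constant on $\square_F$.
\item Let $g_c=\mathrm{diag}(\omega_1(c),\dots,\omega_n(c))$, where $\omega_i(c)$ is the label of $c$ in the $i$-th direction.
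\end{itemize}
Suppose that $c\sim_Ec'$. Then $c$ and $c'$ have the same labels in the directions of $\square_E$, which is (G1).

Suppose in addition that $g_cx=g_{c'}x'$ with $x,x'\in\Delta_E$. In the directions of $\square_E$ we get $x_i=x_i'$. In the other directions we have $x_i,x_i'\geq0$. So again $x_i=x_i'$, and $\omega_i(c)=\omega_i(c')$ if $x_i>0$. Thus the faces of $c$ and $c'$ over $\square_{E(x)}$ have the same image in $(\Theta_q)^n$. They have a common vertex, so they are equal by local injectivity. This is (G2).

The space $K_X$ is the disjoint union of the glued spaces attached to the various chambers $C$. Since $\cS$, the $g_c$ and the set of the $\alpha_F$ do not depend on $X$, Theorem \ref{th:gluing} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:pontryagin}]
Let $K$ be as in Proposition \ref{prop:labelled}, and $X$ as in Proposition \ref{prop:cubical}. The links of the faces of $K_X$ are the links of the cubes of $K$, with their all-right spherical metrics. These links are flag spheres. So $K_X$ is a closed PL manifold, and it is locally $\mathrm{CAT}(-1)$ by Gromov's link criterion. Each component is therefore aspherical, and its universal cover has boundary $S^{n-1}$ by \cite[Section 3b]{DJ}. Hence each component satisfies (ii).

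For (i), we argue as in \cite[Section 7]{CD}. The space $K_X$ is the fibre over $0$ of the map $K\times X\to(\RR/\ZZ)^n$, $(y,x)\mapsto p(y)-\varphi(x)$. For each open cube $\sigma$ of $K$, the restriction of this map to $\sigma\times X$ is a submersion near that fibre: the directions of $\sigma$ are reached by $p$, and the other directions by $\varphi$. By Thom's isotopy lemma, $K_X$ has a product neighbourhood in $K\times X$. So its rational Pontryagin classes are the restrictions of those of $K\times X$.

The rational Pontryagin classes of the hyperbolic manifold $X$ vanish, so those of $K_X$ are pulled back from $K$. The projection $K_X\to K$ has degree $D>0$ for a suitable orientation. Choose a component $M\subset K_X$ on which it has degree $d_2>0$. Then (i) holds with $d=d_1d_2$.
\end{proof}

\begin{remark}
The dimension in Proposition \ref{prop:cubical} cannot be lowered. Take $K=(\Theta_4)^n$ and a component of $K_X$ that contains a vertex, and develop this vertex to $0$. Let $g$ be a diagonal matrix whose entries are fourth roots of unity. The cubes with labels $(\pm g_{11},\dots,\pm g_{nn})$ form a torus in $K$. Over this torus, $K_X$ is a closed hyperbolic manifold, and its component through the vertex develops onto $g\RH^n$. So the limit set contains the union of the spheres $g(\partial\RH^n)$, which is the join of $n$ sets of four points. By the van Kampen--Flores theorem, this join does not embed in $S^{2n-2}$. Hence the group is not isomorphic to a convex cocompact subgroup of $\PU(n-1,1)$ or of $\PO(2n-1,1)$.
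\end{remark}

\section{Thin subgroups of arithmetic lattices}\label{sec:thin}

We return to the gluing datum of Section \ref{sec:polygon}, now with $m=2$.

\begin{lemma}\label{lem:roots}
If $m=2$, then $g_{j-1}^{-1}g_j$ is the complex reflection that fixes $\alpha_j^\perp$ and multiplies $\alpha_j$ by $\zeta_k^{\pm1}$.
\end{lemma}

\begin{proof}
We have $t=\pi/4$. By \eqref{eq:uj}, each $u_j$ is then an eigenvector for the rotations of $\RR^2$, acting on $\CC^2$. The rotation by $2\pi/k$ sends $u_{j-1}$ to $u_{j+1}$, so $u_{j+1}=\zeta_k^{\pm1}u_{j-1}$. Thus $g_{j-1}^{-1}g_j$ fixes $a_j$ and multiplies $a_{j+1}=\alpha_j$ by $\zeta_k^{\pm1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:thin}]
View the form $h$ of \eqref{eq:form} as a quadratic form over $\mathbb F$. The group $\mathrm O^+(h,\OO_{\mathbb F})$ is a cocompact lattice of isometries of $\RH^n$. Let $\Pi$ be its principal congruence subgroup of level $\mathfrak a$, for a non-zero proper ideal $\mathfrak a$. For suitable $\mathfrak a$, the group $\Pi$ is torsion-free and $\Pi\backslash\RH^n$ has injectivity radius as large as we like. The reflections in the basis vectors $e_1$ and $e_2$ normalize $\Pi$.

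Consider the hyperplanes orthogonal to the vectors of $\Pi e_1\cup\Pi e_2$. If two distinct such hyperplanes meet, then the product of their unit normals has absolute value less than one. The same holds for all its conjugates, because the conjugates of $h$ are positive definite. This product is an algebraic integer, so it is zero; this is the argument of \cite{ACT,dGF2}. Two vectors in the same $\Pi$-orbit have product $1$ modulo $\mathfrak a$. Hence distinct hyperplanes in one orbit are disjoint, and hyperplanes in different orbits are disjoint or orthogonal.

Let $\wt C$ be the closure of a complementary component adjacent to $e_1^\perp\cap e_2^\perp$, and let $\Gamma_C$ be its stabilizer in $\Pi$. Then $C=\Gamma_C\backslash\wt C$ is a wedge of angle $\pi/2$. By Lemma \ref{lem:sparse} with $\ell=4$, we can choose $\mathfrak a$ so that $C$ is as sparse as Section \ref{sec:polygon} requires. By Theorem \ref{th:gluing} and Lemma \ref{lem:dense}, we obtain a Zariski dense convex cocompact group $\Gamma\cong\pi_1(M_k)$, where $M_k$ has cone angle $k\pi$.

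Normalize $f$ so that it is the inclusion $\wt C\subset\CH^n$ on one copy of $\wt C$ in $\wt M_k$. On any other copy, $f$ is the composition of the projection to $\wt C$ with an element $u\in\PU(n,1)$. By \eqref{eq:chart} and Lemma \ref{lem:roots}, crossing a facet $F$ multiplies $u$ on the right by one of the complex reflections
\[
x\longmapsto x-(1-\zeta_k^{\pm1})\,h(x,\nu_F)\,\nu_F .
\]
Therefore, $\Gamma$ is contained in the group generated by $\Gamma_C$ and these complex reflections. Each $\nu_F$ is a vector of $\OO_{\mathbb F}^{\,n+1}$ of norm one, so this group lies in $\PU(h,\OO_{\mathbb F(\zeta_k)})$.
\end{proof}

\end{document}
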